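\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\g}{\mathfrak g}
\newcommand{\z}{\mathfrak z}
\newcommand{\m}{\mathfrak m}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Wgr}{\cW^{\mathrm{gr}}}
\newcommand{\quot}{/\!\!/}
\newcommand{\ext}{\textstyle\bigwedge\nolimits}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
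\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Coind}{Coind}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\pr}{pr}

\title{Tilting objects on Hamiltonian reductions by reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
\v{S}penko and Van den Bergh obtained from a magic window a tilting bundle on a hypertoric variety, with a Koszul non-commutative crepant resolution as its endomorphism ring.

We extend their theorem from tori to all connected reductive groups acting on a cotangent representation, and we do not require a commutative resolution to exist. Every generic window category has a tilting object whose endomorphism ring is homologically homogeneous, and Koszul in the conical case. It follows that every affine quiver variety has a twisted non-commutative crepant resolution, even when it has no symplectic resolution.
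\end{abstract}
\maketitle

\section{Introduction}
We work over $k=\mathbb C$. Let $G$ be a connected reductive group with Lie algebra $\g$ and maximal torus $T$. Let $N$ be a representation of $G$ whose kernel $Z$ is finite. Put $W=N\oplus N^*$ and let $\mu:W\to\g^*$ be the moment map. \emph{We do not assume that $\mu$ is flat.} For $\xi\in\z^*:=(\g^*)^G$ let $K_\xi$ be the Koszul complex of $\mu-\xi$, and put
\[
\cY_\xi=(\Spec K_\xi)/G,\qquad Y_\xi=(\mu^{-1}(\xi)\quot G)_{\mathrm{red}},\qquad d=\dim W-2\dim G.
\]

\medskip

Let $(\beta_j)_j$ be the $T$-weights of $N$, and let $\nabla=\sum_j[-\beta_j/2,\beta_j/2]\subset X(T)_{\mathbb R}$. For $\delta\in X(G)_{\mathbb R}$ and $\kappa\in X(Z)$ put
\[
\cL=\{\chi\in X(T)^+\cap(\delta+\nabla)\mid\chi|_Z=\kappa\},\qquad U=\bigoplus_{\chi\in\cL}V(\chi).
\]
The \emph{window category} $\cW_\xi\subset D^b(\operatorname{coh}\cY_\xi)$ consists of the objects whose direct image on $W/G$ lies in the thick subcategory generated by $U\otimes\cO_W$. It comes from \cite{SV1,HLS}. For quivers it is the reduced quasi-BPS category of \cite{PT1}. We call $(\delta,\kappa)$ \emph{generic} if no $\chi\in X(T)$ with $\chi|_Z=\kappa$ lies on the boundary of $\delta+\nabla$.

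\medskip

A character $\theta\in X(G)$ is \emph{generic} if it lies in no proper subspace spanned by $T$-weights of $W\oplus\g$. In that case $\cY_\xi^{ss,\theta}$ is a smooth Deligne--Mumford stack, and a small perturbation of $\delta$ along $\theta$ makes $(\delta,\kappa)$ generic for all $\kappa$. However, generic pairs $(\delta,\kappa)$ often exist when there is no generic $\theta$, even for semisimple $G$.

Our main result is as follows.
\begin{theorem}\label{th:main}
Assume that $(\delta,\kappa)$ is generic. There are objects $\cT_\xi\in\cW_\xi$, $\xi\in\z^*$, such that the following holds with $\Lambda_\xi=\End(\cT_\xi)$.
\begin{enumerate}
\item\label{m1} $\cT_\xi$ is a tilting object: it generates $\cW_\xi$ as a thick subcategory and $\Ext^{\ne0}(\cT_\xi,\cT_\xi)=0$. If $\cW_\xi\neq0$, then $\Lambda_\xi$ is finite over $k[W]^G$ and homologically homogeneous of dimension $d$. Hence $\cW_\xi\cong D^b(\operatorname{mod}\Lambda_\xi)$.
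\item\label{m2} The $\Lambda_\xi$ are the fibres of a graded algebra $\Lambda$ which is free over $k[\z^*]$.
\item\label{m3} $\cT_\xi$ is a vector bundle wherever $\mu$ is smooth, and it is a maximal Cohen--Macaulay module if $\mu$ is flat. If $\theta$ is generic and $(\delta,\kappa)$ is generic for all $\kappa$, then $\bigoplus_\kappa\cT_\xi$ restricts to a tilting bundle on $\cY_\xi^{ss,\theta}$ with the same endomorphism ring.
\item\label{m4} Suppose that $Y_\xi$ is irreducible and that $\mu^{-1}(\xi)$ contains a closed orbit with stabilizer $Z$. Then $\Lambda_\xi$ is a twisted non-commutative crepant resolution (NCCR) of the normalization of $Y_\xi$. It is untwisted if $\kappa$ extends to $G$.
\item\label{m5} $\Lambda_0$ is Koszul for a grading induced by the dilation action on $W$.
\end{enumerate}
\end{theorem}
Here a twisted NCCR of a normal Gorenstein domain is a reflexive Azumaya algebra which is Cohen--Macaulay and has finite global dimension \cite[\S3]{SV1}.

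\begin{corollary}\label{cor:quiver}
For every quiver, dimension vector $v$ and deformation parameter $\xi$, the affine quiver variety $\mathfrak M_\xi(v)$, if non-empty, has a twisted NCCR. For $\xi=0$ it may be chosen Koszul.
\end{corollary}
An example is the quiver with one vertex and $g\ge2$ loops in dimension $v\ge2$. It gives local models for moduli spaces of sheaves on K3 surfaces, and these have no symplectic resolution unless $g=v=2$ \cite{KLS}.

For $G=T$ one finds $\cT_\xi=U\otimes K_\xi$, and we recover the main theorem of \cite{SV2}; see also \cite{MW}. On symplectic resolutions tilting bundles were constructed by Kaledin \cite{Kal}, using quantization in characteristic $p$. Koszulity was established for Slodowy varieties in \cite{BM} and for Coulomb branches in \cite{Web}. In general it depends on a positivity property of the grading, conjectured in \cite{Hik}. For $T^*\mathrm{Gr}(2,n)$ a tilting bundle was obtained from windows in \cite{Tseu}. All of these results start from a commutative resolution. Without one, P\u adurariu and Toda \cite{PT1,PT2} proposed quasi-BPS categories as twisted \emph{categorical} crepant resolutions. Theorem \ref{th:main} shows that for quivers these are derived categories of twisted NCCRs.

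\begin{remark}
The proof in \cite{SV2} uses that the equations of $\mu^{-1}(\xi)$ are invariant. For non-abelian $G$ the Koszul complex involves $\ext\g$, so $U\otimes K_\xi$ usually does not lie in $\cW_\xi$. The summands of our $\cT_0$ come instead from simple perverse coherent modules over a Clifford algebra on $\g$.
\end{remark}
\begin{remark}
Genericity cannot be dropped. Let $G_m$ act on $N=k^e$ with weight $1$, and take $\delta=e/2$. Then $\cW_0$ contains a twist of $\cO_N$, which has self-extensions in arbitrarily high degree. So \eqref{m1} fails.

Every symplectic representation of a torus has the form $N\oplus N^*$, but this is not so for general $G$. We use the decomposition in \S\ref{sec:simple}, and we do not know whether the theorem holds without it.
\end{remark}

\section{Acknowledgement}
Several of the ideas below are borrowed. The nilpotent support in Lemma \ref{lem:bgg} and the duality in Proposition \ref{prop:dual} were found for quivers by P\u adurariu and Toda. Transporting a perverse coherent t-structure through Koszul duality is in the spirit of \cite{CW}, and deducing positivity from Frobenius weights follows \cite{Bez06,BM}. Lemma \ref{lem:pure} is a version of the purity theorem of \cite{CKS,KK}. Its use was suggested by the description of simple modules as intersection complexes in \cite{BFS}.

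\section{The tilting object in $\cW_0$}
From now on $(\delta,\kappa)$ is generic. Thus all $T$-weights of $U$ lie in the interior of $\delta+\nabla$. Modules and morphisms are $G$-equivariant unless stated otherwise. We write $\rho$ for the half sum of the positive roots and $w_0$ for the longest element of the Weyl group. The roots of the Borel subgroup $B$ are the negative ones.

\subsection{Matrix factorizations}
Put $X=W\times\g$, $S=k[\g]$, $R=k[W]^G$ and $f_\xi(w,x)=\langle\mu(w)-\xi,x\rangle$. Linear functions on $\g$ have cohomological degree $2$. A \emph{factorization} is a finitely generated graded projective $k[X]$-module with an endomorphism $D$ of degree one such that $D^2=f_\xi$.

Koszul duality \cite{Isik}, \cite[\S2.3]{Toda} is an $R$-linear dg equivalence between $D^b(\operatorname{coh}\cY_\xi)$ and the homotopy category of factorizations. It sends a dg $K_\xi$-module $Y$, finitely generated projective over $k[W]$, to $(Y\otimes S,\,d_Y+\sum_j\epsilon_jx_j)$. Here $(\epsilon_j)$ and $(x_j)$ are dual bases of $\g\subset K_\xi$ and $\g^*\subset S$. Setting $x=0$ recovers $Y$ as a complex on $W$. By homological perturbation, $\cW_\xi$ therefore consists of the factorizations homotopy equivalent to one whose underlying module is a summand of a sum of shifts of $U\otimes k[X]$.

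For $\xi=0$ we refine the cohomological degree $c$ by an \emph{internal degree} $n$ and a \emph{charge}. Let $(e_j)$, $(e_j^*)$ be dual weight bases of $N$, $N^*$, with coordinates $(y_j)$, $(z_j)$. We set
\[
\begin{array}{c|rrrrr}
&y_j&z_j&x_j&e_j&e_j^*\\\hline
c&0&0&2&1&1\\
n&1&1&-2&-1&-1\\
\text{charge}&-1&1&0&1&-1
\end{array}
\]
The word ``graded'' now refers to $n$ and the charge, and $\Hom$'s are summed over all their shifts. Let $\Wgr$ be the graded version of $\cW_0$. The degree $2c+n$ is positive on the variables of $k[X]$, so Nakayama's lemma applies. In particular a graded factorization is contractible if its fibre at the origin is acyclic, and it lies in $\Wgr$ if and only if the cohomology of this fibre involves only summands of $U$.

We also let $\xi$ vary, with the linear functions on $\z^*$ in internal degree $2$. This gives graded factorizations on $X\times\z^*$, a dg algebra $\tilde K$ and a window category $\tilde\cW$.

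\begin{lemma}\label{lem:adj}
The inclusions of $\cW_\xi$, $\Wgr$ and $\tilde\cW$ in the corresponding categories of factorizations have right adjoints $\pr$. These commute with specialization of $\xi$.
\end{lemma}
\begin{proof}
For dominant $\chi$ we have $\chi\in\delta+\nabla$ if and only if $\chi+\rho\in\delta+\nabla+\sum_{\alpha>0}[-\alpha/2,\alpha/2]$, as one sees by pairing with dominant coweights. Hence \cite[Theorem 1.6.1]{SV1}, applied to the quasi-symmetric representation $X$, says that $\Gamma=\End(U\otimes k[X])$ has finite global dimension.

For a factorization $Y$, the $\Gamma$-module $\Hom(U\otimes k[X],Y)$ is finitely generated and has a differential with square $f_\xi$. Every such curved module is a quotient of one of the form $P\oplus P[-1]$ with $P$ projective. So it has a finite resolution by curved modules which are projective over $\Gamma$. The totalization defines $\pr Y\to Y$, and $\Hom(P,-)$ makes this a quasi-isomorphism for all $P$ in the window. In the family the resolution consists of flat $k[\z^*]$-modules, so it may be specialized.
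\end{proof}

\subsection{Clifford modules}
Let $C$ be the $S$-algebra generated by $W$ with relations $w^2=\mu(w)\in\g^*\subset S$. As an $S$-module it is $S\otimes\ext W$. It is concentrated in degree zero for $i:=c+n$. We regard complexes of graded $C$-modules as complexes for the degree $i$, and insert the sign $(-1)^i$ to make the differential anticommute with $W$.

Let $D^b(C)$ be the bounded derived category of finitely generated graded $C$-modules. Each object is represented by a bounded complex $M$ which is finitely generated and free over $S$. Put
\[
\Phi M=\Bigl(M\otimes k[W],\ d_M+\sum_j(e_jy_j+e_j^*z_j)\Bigr).
\]
This is a graded factorization of $f_0$ whose fibre at the origin is $M\otimes_Sk$. So $\Phi$ is an exact functor on $D^b(C)$. Let $\cN\subset\g$ be the nilpotent cone.

\begin{lemma}\label{lem:bgg}
Every $P\in\Wgr$ is isomorphic to some $\Phi M$, and any such $M$ is supported on $\cN$.
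\end{lemma}
\begin{proof}
The non-equivariant $\Hom$ complex $\Hom_{k[X]}(\Phi C,P)=P\otimes\ext^\bullet W^*$ is a complex of $C$-modules. Filter it by $c$ plus the exterior degree. The leading part of the differential is then the Koszul differential of $(y,z)$. Hence evaluation at $1\in C$ is a quasi-isomorphism onto $P/(y,z)P$. In particular this complex is represented by some $M\in D^b(C)$. The adjoint map $\Phi M\to P$ is a quasi-isomorphism modulo $(y,z)$, and so it is a homotopy equivalence.

Suppose that $M$ is not supported on $\cN$. Its support then contains some $0\ne s\in\operatorname{Lie}T$. Choose a real coweight $\lambda\ne0$ orthogonal to all $\beta_j$ with $\beta_j(s)=0$. The pairs $e_j,e_j^*$ with $\beta_j(s)\ne0$ generate a matrix algebra acting on $H^*(M\otimes^L_Sk_s)\neq0$. So this space contains a spin module, and hence two $T$-weights whose values on $\lambda$ differ by $\sum_j|\langle\lambda,\beta_j\rangle|$. This number is the width of $\nabla$ in the direction $\lambda$. On the other hand the minimal free $S$-resolution of $M$ is generated by summands of $U$. So both $T$-weights are interior points of $\delta+\nabla$, a contradiction.
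\end{proof}

\subsection{Perverse coherent sheaves}
Let $\cP$ be the category of graded perverse coherent sheaves on $\cN/G$, normalized so that $\cO_\cN\in\cP$. Let $A_\chi$ be the derived direct image of $\cO(\chi)$ under the Springer resolution $G\times^B\mathfrak n\to\cN$. We recall the following from \cite{Bez03,Ach}, omitting shifts of the grading.\footnote{The references in this subsection treat semisimple or simple groups. Their constructions are compatible with products and central isogenies, and tori are trivial to handle. See also \cite{AR}.}
\begin{enumerate}
\item[(a)] $\cP$ has finite length and is stable under tensoring with representations. Its bounded derived category is that of graded coherent sheaves on $\cN/G$. Its simple objects $F_\chi$ are indexed by $X(T)^+$.
\item[(b)] All $A_\chi$ lie in $\cP$. For dominant $\chi$, the $F_\nu$ with $\nu\le\chi$ generate the same triangulated category as the $A_\nu$ with $\nu\le\chi$ dominant. Moreover $F_\chi$ is a quotient of $A_{w_0\chi}$, and $\Ext^*(A_{w_0\chi},F_\nu)=0$ unless $\chi\le\nu$.
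\end{enumerate}
The ideal of $\cN$ is generated by a regular sequence of invariants. Let $J$ be their span, so that $J^*$ lives in internal degrees $\ge2$. For $F,F'\in\cP$ the complex $\RHom_S(F,F')$ has a finite filtration with subquotients
\begin{equation}\label{eq:gN}
\RHom_\cN(F,F')\otimes\ext^jJ^*[-j].
\end{equation}
So the $F_\chi$ are also the simple objects of a bounded t-structure on the complexes of $S$-modules supported on $\cN$. The \emph{constituents} of a complex are the composition factors of its cohomology objects for this perverse t-structure.

\begin{lemma}\label{lem:serre}
Let $M$ be a bounded complex of finitely generated graded $S$-modules supported on $\cN$. Then $M\otimes^L_Sk$ involves only summands of $U$ if and only if all constituents of $M$ are of the form $F_\chi$ with $\chi\in\cL$.
\end{lemma}
\begin{proof}
The set $\cL$ is a lower set in $X(T)^+$. The complex $A_\nu\otimes^L_Sk$ is computed by $H^*(G/B,\cO(\nu)\otimes\ext^\bullet(\g/\mathfrak n)^*)$. Adding $\rho$ to a $T$-weight of $\ext^\bullet(\g/\mathfrak n)^*$ gives a point of the convex hull of the Weyl orbit of $\rho$. By Bott's theorem, for dominant $\nu$ only highest weights $\le\nu$ occur. Together with (b) this proves the ``if'' part.

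Conversely assume that $M$ is built from the $V(\nu)\otimes S$, $\nu\in\cL$, and has a constituent $F_\chi$ with $\chi\notin\cL$. We may take $\chi$ maximal. By Grothendieck duality, up to a shift,
\[
\RHom_S(A_{w_0\chi},V(\nu)\otimes S)=R\Gamma\bigl(B,V(\nu)\otimes k[\mathfrak n]\otimes(-w_0\chi)\bigr).
\]
A character of $B$ has no cohomology unless it is $\le0$. So the right-hand side vanishes unless $\chi\le\nu$, and therefore $\RHom_S(A_{w_0\chi},M)=0$. But by (b) and \eqref{eq:gN}, the functor $\RHom_S(A_{w_0\chi},-)$ kills all constituents other than $F_\chi$. On $F_\chi$ its lowest cohomology is non-zero and lies in degree $0$. So $\RHom_S(A_{w_0\chi},M)$ is non-zero in the lowest degree in which $F_\chi$ occurs, a contradiction.
\end{proof}

Let $\mathrm{Fl}$ be the affine flag variety of the Langlands dual group over $\bar{\mathbb F}_q$, and fix an isomorphism $\bar{\mathbb Q}_\ell\cong k$. Let $\cZ(V)$ be Gaitsgory's central sheaf \cite{Ga}. Write $x$ for the tautological endomorphism of $V\otimes F$ acting on the factor $V$. It has internal degree $-2$.

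\begin{theorem}[{\cite[Theorem 1, Proposition 1]{AB}, \cite[Theorems 1, 2]{Bez09}}]\label{th:AB}
There is an equivalence $\Upsilon$ between the ungraded version of $\cP$ and a Serre quotient of the category of Iwahori equivariant perverse sheaves on $\mathrm{Fl}$. It sends $\cO_\cN$ to the unit object. It satisfies $\Upsilon(V\otimes F)\cong\cZ(V)\star\Upsilon(F)$, with $x$ corresponding to the logarithm of the monodromy of $\cZ(V)$. It intertwines dilation by $q$ with Frobenius.
\end{theorem}
Thus a grading on $F$ gives a Weil structure on $\Upsilon(F)$. We normalize so that the composition factors of $V\otimes\cO_\cN$ get the weights which they have in the mixed sheaf $\cZ(V)$.\footnote{Morphisms between the $V\otimes\cO_\cN$ are generated by maps of representations and by the operators $x$, so the two Weil structures act on them in the same way. Hence they differ by a natural automorphism. Up to a unipotent factor this is a scalar depending only on the central character of $V$.} Each $F_\chi$ is a subquotient of $V(\chi)\otimes\cO_\cN$. So every simple $F\in\cP$ has a \emph{weight} $\wt F\in\mathbb Z$, and for such $F$ the isomorphism $\Upsilon(V\otimes F)\cong\cZ(V)\star\Upsilon(F)$ respects the weights of composition factors. Raising internal degrees by one raises weights by one.

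By \cite[5.3.5, 5.3.8]{BBD}, objects of $\cP$ have weight filtrations with semisimple subquotients. Using (a) and \eqref{eq:gN} we get, for simple $F,F'$,
\begin{equation}\label{eq:mixed}
\Ext^i_S(F,F')_n=0\quad\text{unless}\quad n\ge i+\wt F'-\wt F.
\end{equation}

Let $F$ be simple of weight $0$ and put $H=V^{\otimes p}\otimes F$. For $I\subset\{1,\dots,p\}$ let $x_I$ be the product of the operators $x$ on the tensor factors in $I$. The signed projections and inclusions define complexes in $\cP$ with terms
\[
\cK^a=\bigoplus_{|I|=a}H/\ker x_I,\qquad \cK'^{\,-a}=\bigoplus_{|I|=a}\im x_I .
\]
They are graded as quotients and as subobjects of $H$, respectively.

\begin{lemma}\label{lem:pure}
$H^a(\cK)$ has weights $\le a$, and $H^{-a}(\cK')$ has weights $\ge-a$.
\end{lemma}
\begin{proof}
Lift $\Upsilon(F)$ to a simple perverse sheaf $\cF$ of weight $0$ on $\mathrm{Fl}$. It suffices to prove the same statement for $H=\cZ(V)^{\star p}\star\cF$ with its $p$ monodromy operators.

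Let $\mathcal G$ be the Bruhat--Tits group scheme over $\mathbb A^1$ with Iwahori level at $0$. Its Grassmannian $\mathrm{Gr}_{\mathcal G}\to\mathbb A^1$ has special fibre $\mathrm{Fl}$. Let $\mathcal S$ be the middle extension of the Satake sheaf of $V$ from the part over $G_m$. It is pure of weight $1$ and its nearby cycles are $\cZ(V)$ \cite{Zhu,AR}.

Consider the space over $\mathbb A^p$ of chains of modifications of the trivial $\mathcal G$-torsor at the points $t_1,\dots,t_p,0$. Locally in the smooth topology it is $\mathrm{Gr}_{\mathcal G}^p\times\mathrm{Fl}$, and it carries the twisted product $\tilde\cM$ of $p$ copies of $\mathcal S$ and $\cF$. Let $m$ be the ind-proper map which forgets the intermediate torsors. Over $0\in\mathbb A^p$ it is the convolution map to $\mathrm{Fl}$. Let $\cM$ be the largest summand of ${}^pH^0(m_*\tilde\cM)$ without composition factors supported on $t_1\cdots t_p=0$. It is pure of weight $p$, and by the decomposition theorem it is geometrically a summand of $m_*\tilde\cM$.

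Let $\psi_j,\phi_j$ be the t-exact unipotent nearby and vanishing cycles for $t_j$, and let $\iota_j$ be the inclusion of $t_j=0$. By proper base change and the K\"unneth formula,
\[
\psi_p\cdots\psi_1\cM=\psi_p\cdots\psi_1m_*\tilde\cM=H,
\]
and the monodromy of $\psi_j$ acts on the $j$-th factor. The natural map
\[
\iota_j^*\psi_{j-1}\cdots\psi_1\to\psi_{j-1}\cdots\psi_1\iota_j^*
\]
is an isomorphism on external products. So it is an isomorphism on $\tilde\cM$, on $m_*\tilde\cM$ and on its summand $\cM$. As $\iota_j^*\cM[-1]$ is perverse, $\cM_j:=\psi_{j-1}\cdots\psi_1\cM$ has no quotient supported on $t_j=0$. Dually it has no such subobject.

The same holds for any $E$ which is both a quotient and a subobject of $\cM_j$. For such $E$ the map $\mathrm{can}:\psi_jE\to\phi_jE$ is surjective and $\mathrm{var}:\phi_jE\to\psi_jE(-1)$ is injective. So $\phi_jE$ is the image of the logarithm of monodromy. By induction on $j$, applying $\phi_j$ for $j\in I$ and $\psi_j$ for $j\notin I$ turns $\cM$ into $H/\ker x_I\cong\im x_I(-|I|)$. Under this identification the maps $\mathrm{can}$ are the projections and the maps $\mathrm{var}$ are the inclusions.

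Let $\iota$ be the inclusion of the fibre over $0\in\mathbb A^p$. Iterating the triangles $\iota_j^*[-1]\to\psi_j\to\phi_j$ shows that $\cK$ computes the perverse cohomology of $\iota^*\cM[-p]$. In the same way $\cK'$ computes that of $\iota^!\cM[p](p)$. These two complexes have weights $\le0$ and $\ge0$, respectively, and the lemma follows from \cite[5.4.1]{BBD}.
\end{proof}

\subsection{The simple objects}\label{sec:simple}
The functor $C\otimes_S-=\ext W\otimes-$ is exact for the perverse t-structure. Hence this t-structure lifts to the objects of $D^b(C)$ supported on $\cN$, with t-exact forgetful functor (compare \cite[\S6.2]{BM}). Its heart has finite length.

For $M\in D^b(C)$ let $M_a$ be the part of charge $a$. Put
\[
M^\flat=\Bigl(M\otimes k[y]^\vee,\ d_M+\sum e_jy_j\Bigr),\qquad
M^\sharp=\Bigl(M\otimes k[z],\ d_M+\sum e_j^*z_j\Bigr),
\]
where $(-)^\vee$ is the graded dual. These complexes of $S$-modules compute the homology of $\ext N$ and the cohomology of $\ext N^*$ with coefficients in $M$. For $F\in\cP$ placed in charge $0$ put
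\[
\Ind F=C\otimes_{S\otimes\ext N^*}F,\qquad \Coind F=\Hom_{S\otimes\ext N}(C,F).
\]
Both are perverse. Their parts of charge $a$ are $\ext^aN\otimes F$, with internal degrees shifted by $-a$ and by $+a$, respectively. The canonical map $\Ind F\to\Coind F$ is $\pm\ext^ax$ in charge $a$.

Let $L$ be a simple object of the heart, shifted so that its lowest charge is $0$. Then $L^\flat_0\cong L_0\cong L^\sharp_0$, and hence
\[
\Hom(\Ind F,L)=\Hom(F,L_0),\qquad\Hom(L,\Coind F)=\Hom(L_0,F)
\]
in charge zero. A simple subobject $F\subset L_0$ gives a surjection $\Ind F\to L$, so $L_0=F$. Likewise $L$ embeds in $\Coind F$. Therefore
\begin{equation}\label{eq:simple}
L=\im(\Ind F\to\Coind F),
\end{equation}
and $L$ is determined by $F$. We call $L$ \emph{normalized} if moreover $\wt F=0$.

\begin{proposition}\label{prop:ext}
Let $L,L'$ be normalized simple objects. Then $\Hom^c(\Phi L,\Phi L')_n=0$ for $c>0$. It also vanishes for $c+n\le0$, except for the scalars when $L=L'$.
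\end{proposition}
\begin{proof}
Put $F=L_0$ and $F'=L'_0$. The perverse cohomology of $L^\flat_p$ is that of the complex with terms $L_{p-j}\otimes\Sym^jN$ in degree $-j$. Take $V=N$ in Lemma \ref{lem:pure}. The symmetric group acts on $\cK$ by permuting the tensor factors and, with the Koszul sign, the subsets $I$. Its invariants in degree $a$ are
\[
\bigl((\ext^aN\otimes F)/\ker\ext^ax\bigr)\otimes\Sym^{p-a}N,
\]
and the differential is the Koszul differential up to non-zero scalars. By \eqref{eq:simple} this is the complex for $L^\flat_p$, once cohomological and internal degrees are both lowered by $p$. Hence ${}^pH^{-j}(L^\flat_p)$ has weights $\le-j$.

In the same way the complex for $L'^{\sharp}_p$ is the invariant part of $\cK'$, with both degrees raised by $p$. Hence ${}^pH^j(L'^{\sharp}_p)$ has weights $\ge j$. In both cases only $j\ge0$ occurs. For $j=0$ only $p=0$ contributes, and it gives $F$ and $F'$, respectively.

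As a graded space, the $\Hom$ complex from $\Phi L$ to $\Phi L'$ is
\[
\bigoplus_{p,p'}\Hom_S(L^\flat_p,L'^{\sharp}_{p'}).
\]
Its differential is that of the summands plus two further terms, namely composition with $\sum e_jy_j$ on $L'$ and with $\sum e_j^*z_j$ on $L$. Both terms raise $p$ and $p'$ by one. The filtration by $p$ is finite in each degree. So it is enough to bound the groups $\Ext^i_S(L^\flat_p,L'^{\sharp}_{p'})_n$, where $i=c+n$. By \eqref{eq:mixed} and the weight estimates they vanish unless $n\ge i$, that is, unless $c\le0$. For $i\le0$ the only contribution is $\Hom(F,F')$.
\end{proof}

Let $F$ be the simple object of weight $0$ given by the trivial skyscraper sheaf at $0\in\cN$, and let $V$ be irreducible. Then $V\otimes F$ is simple and $x$ acts on it by zero. So it has weight $0$ by Lemma \ref{lem:pure} with $p=1$. With $W$ acting by zero it is a normalized simple object, and its image under $\Phi$ is $K_0\otimes V$ up to a shift independent of $V$. We absorb this shift in $\Phi$. Proposition \ref{prop:ext} then gives, for normalized $L$ and all $V$,
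\begin{equation}\label{eq:mcm}
\Hom^{>0}(K_0\otimes V,\Phi L)=0=\Hom^{>0}(\Phi L,K_0\otimes V).
\end{equation}

We define
\[
\cT_0=\bigoplus\Phi L,
\]
the sum being over the normalized simple $L$ with $\Phi L\in\Wgr$. By Lemma \ref{lem:serre} and \eqref{eq:simple} there are at most $|\cL|$ summands.

\begin{proposition}\label{prop:silting}
The shifts of $\cT_0$ generate $\Wgr$, and $\Hom^{>0}(\cT_0,\cT_0)=0$. The algebra $\Lambda_0=\End(\cT_0)$ is $\mathbb N$-graded by $n$, and its part of degree zero is a product of copies of $k$.
\end{proposition}
\begin{proof}
By Lemma \ref{lem:bgg} an object of $\Wgr$ is $\Phi M$ with $M$ supported on $\cN$. Let $L$ be a composition factor of the perverse cohomology of $M$ in $D^b(C)$. The constituents of $L$ are among those of $M$, so $\Phi L\in\Wgr$ by Lemma \ref{lem:serre}. This proves generation. The other claims follow from Proposition \ref{prop:ext}.
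\end{proof}

\section{Proofs}
It remains to exclude negative self-extensions, to bound the global dimension and to vary $\xi$. Let $\m$ be the augmentation ideal of $R$.

\begin{proposition}\label{prop:dual}
For $P,Q\in\Wgr$ the $R$-module $\Hom^*(P,Q)$ is finitely generated. There is a quasi-isomorphism, natural in $P$ and $Q$ at the dg level, which shifts internal degrees by $d$:
\begin{equation}\label{eq:dual}
R\Gamma_\m\RHom(P,Q)\cong\RHom(Q,P)^\vee(d)[-d].
\end{equation}
\end{proposition}
\begin{proof}
The cohomology of the non-equivariant $\Hom$ complex is finitely generated over $k[X]$. It is killed by the partial derivatives of $f_0$. By Lemma \ref{lem:bgg} it is also killed by a power of the augmentation ideal of $S^G$. So it is supported on the pairs $(w,x)$ with $x$ nilpotent and $xw=0$.

For such a pair let $\gamma$ be a Jacobson--Morozov cocharacter of $x$. Then $\lim_{t\to0}\gamma(t)(w,x)$ exists and lies in $W\times\{0\}$. Hence the elements of $k[X]^G$ of positive degree in $x$ act nilpotently on $\Hom^*(P,Q)$. This proves finite generation over $R$.

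Put $W'=W^{\oplus r}$, $X'=X\times W'$ and $R'=k[X']^G$, with $r\ge\dim G+2$. In $X'$ the points with non-closed orbit or with stabilizer larger than $Z$ form a subset of codimension at least $r+1-\dim G\ge2$. This follows from the Hilbert--Mumford criterion and a dimension count. So $G/Z$ acts generically in the sense of \cite{SV1}. We use three facts about the modules of covariants $M(V)=(V\otimes k[X'])^G$, for representations $V$ of $G/Z$.
\begin{itemize}
\item $R'$ is Gorenstein with canonical module $\omega_{X'}^G$ \cite[Theorem 4.1.7]{SV1}.
\item $\Hom_{R'}(M(V),R')=M(V^*)$ \cite[Lemma 4.1.3]{SV1}.
\item $M(V)$ is Cohen--Macaulay if the $T$-weights of $V$ are interior to $2(r+1)\nabla$. Indeed the highest weights of $V^*$ are then strongly critical, and \cite[Theorem 4.4.3]{SV1} applies.
\end{itemize}
Take $P,Q$ generated by summands of $U$. Tensor their non-equivariant $\Hom$ complex with the Koszul resolution of $k$ over $k[W']$, and let $E(P,Q)$ be the invariants. This complex is quasi-isomorphic to $\RHom(P,Q)$. Its underlying module is some $M(V)$. The $T$-weights of $V$ are sums of an interior point of $2\nabla$ and a point of $2r\nabla$, so $M(V)$ is Cohen--Macaulay. The supertrace and the wedge product give a perfect $R'$-valued pairing between $E(P,Q)$ and $E(Q,P)$.

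Graded local duality over $R'$, applied termwise, now identifies the local cohomology of $E(P,Q)$ with a shift of $E(Q,P)^\vee$. By the nilpotence proved above we may take local cohomology with respect to $\m$.

We compute the shift. We have $\dim R'=(r+1)\dim W$, and the generator of $\omega_{R'}$ has
\[
(c,n)=(2\dim\g,\ (r+1)\dim W-2\dim\g).
\]
So the socle of $R\Gamma(R')$ lies in degree $(d+r\dim W,-d-r\dim W)$. The top term of the Koszul complex contributes $(-r\dim W,r\dim W)$. The sum is $(d,-d)$.
\end{proof}

Let $\cA=\RHom(\cT_0,\cT_0)$, a graded dg $R$-algebra. Its cohomology is finite over $R$ and lies in degrees $\le0$. By Proposition \ref{prop:silting}, $\Psi=\RHom(\cT_0,-)$ identifies $\Wgr$ with the perfect graded $\cA$-modules.

\begin{proposition}\label{prop:reg}
Every graded dg $\cA$-module $M$ whose cohomology is finite over $R$ is perfect.
\end{proposition}
\begin{proof}
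We work in the unbounded derived category of graded $K_0$-modules. The object $Y=M\otimes^L_\cA\cT_0$ is bounded above and has coherent cohomology. Let $V$ be an irreducible representation, viewed as a $k[W]$-module at the origin, and put $I_V=\Hom_{k[W]}(K_0,V)$. By adjunction
\[
\RHom_{k[W]}(Y,V)=\RHom_\cA(M,\Psi I_V),\qquad\Psi I_V=\RHom_{k[W]}(\cT_0,V).
\]
The module $\Psi I_V$ has finite dimensional cohomology, and it vanishes unless $V\subset U$. It is perfect, since it equals $\Psi\pr I_V$. So $\Psi I_V=R\Gamma_\m\Psi I_V$, and by \eqref{eq:dual} it lies in the thick subcategory generated by the shifts of $\cA^\vee$.

As $\RHom_\cA(M,\cA^\vee)=M^\vee$ is bounded, so is $\RHom_{k[W]}(Y,V)$. Thus the minimal free resolution of $Y$ over $k[W]$ is finite and involves only summands of $U$. In other words $Y\in\Wgr$.

Let $M'$ be the cone of the unit $M\to\Psi Y$. The counit is an isomorphism on $Y\in\Wgr$, so $M'\otimes^L_\cA\cT_0=0$. Hence $\RHom_\cA(M',\cA)=0$. Let $M''$ be the tensor product of $M'$ with the Koszul complex on a set of generators of $\m$. Then
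\[
0=\RHom_\cA(M'',\cA)=\RHom_\cA(M'',R\Gamma_\m\cA)=M''^\vee(d)[-d].
\]
Nakayama's lemma gives $M'=0$. So $M\cong\Psi Y$ is perfect.
\end{proof}

\begin{proof}[Proofs of Theorem \ref{th:main}\eqref{m1}, \eqref{m2} and \eqref{m5}]
Assume first that $\cT_0\ne0$. By Proposition \ref{prop:reg} we have $\Lambda_0=H^0(\cA)=\Psi Y$ for some $Y\in\Wgr$. The complex $E=\RHom(Y,Y)=\RHom_\cA(\Lambda_0,\Lambda_0)$ has no negative cohomology, and $H^0(E)=\Lambda_0$. So \eqref{eq:dual} gives $H^j_\m(E)=0$ for $j>d$. The top non-vanishing degree of $H_\m^*(E)$ is $\max_j(j+\dim H^j(E))$, by Grothendieck's non-vanishing theorem. Hence $\Lambda_0$ has Krull dimension at most $d$ over $R$.

Each $H^j(\cA)$ is a $\Lambda_0$-module and vanishes for $j>0$. Therefore $H^j_\m(\cA)=0$ for $j>d$. By \eqref{eq:dual} this means that $H^{<0}(\cA)=0$, so $\cA\cong\Lambda_0$.

Now \eqref{eq:dual} says that $\Lambda_0$ is Cohen--Macaulay of dimension $d$, with canonical bimodule $\Lambda_0(-d)$. In particular it is free of finite rank over a graded polynomial subring $R_1\subset R$ in $d$ variables. It has finite global dimension by Proposition \ref{prop:reg}. So it is homologically homogeneous \cite[\S2]{StV}. By \cite[Proposition 4.1]{SV2}, an $\mathbb N$-graded homologically homogeneous algebra of dimension $d$ with semisimple part of degree zero is Koszul if its canonical bimodule is generated in degree $d$. This proves \eqref{m5}.

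Next we deform, allowing $\cT_0=0$. Since $\Hom^2(\cT_0,\cT_0)=0$, the differential of $\cT_0$ extends order by order in $\xi$ to one with square $f_\xi$. The term of order $j$ has coefficients of degree $(c,n)=(1,-2j)$. The endomorphism complex vanishes in this degree for $j\gg0$, so the process stops. We obtain $\tilde\cT\in\tilde\cW$, and we let $\cT_\xi$ be its specialization at $\xi$.

The endomorphism complex of $\tilde\cT$ is free over $k[\z^*]$, and its fibre at $0$ has cohomology only in degree zero. By Nakayama's lemma it is quasi-isomorphic to an algebra $\Lambda$ which is free over $k[\z^*]$. Thus $\RHom(\cT_\xi,\cT_\xi)$ is the fibre $\Lambda_\xi$ of $\Lambda$, which proves \eqref{m2}. The algebra $\Lambda_\xi$ has a filtration with associated graded algebra $\Lambda_0$. So it has finite global dimension and, if non-zero, it is finite and free over $R_1$. Hence it is homologically homogeneous of dimension $d$. The algebra $\Lambda$ has finite global dimension as well.

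It remains to prove generation. Let $Y\in\cW_\xi$. The module $\Hom^*(Y,\cT_\xi)$ is finite over $k[X]^G$. Invariants of positive degree in $x$ act on it by zero, because $\Hom^{>0}(\cT_\xi,\cT_\xi)=0$. So $\RHom(Y,\cT_\xi)$ is perfect over $\Lambda_\xi$. This yields a triangle $Y'\to Y\to Y''$ in which $Y''$ lies in the thick subcategory generated by $\cT_\xi$ and $\RHom(Y',\cT_\xi)=0$.

The same construction works in $\tilde\cW$. There the specialization of $Y'$ at $0$ vanishes by Proposition \ref{prop:silting}, so $Y'=0$ by Nakayama's lemma. Hence $\tilde\cT$ generates $\tilde\cW$. In particular it generates each $\pr(\tilde K\otimes V)$, and by Lemma \ref{lem:adj} $\cT_\xi$ generates each $\pr(K_\xi\otimes V)$.

Returning to $Y'\in\cW_\xi$, we find that $\RHom(Y',K_\xi\otimes V)=0$ for all $V$. Since $K_\xi$ is Gorenstein, this forces $Y'=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}\eqref{m3}]
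By Nakayama's lemma \eqref{eq:mcm} also holds for $\tilde\cT$ and $\tilde K$, and hence for $\cT_\xi$ and $K_\xi$. It says that $\cT_\xi$ and its $K_\xi$-dual both lie in degrees $\le0$. Where $\mu$ is flat, $K_\xi$ is quasi-isomorphic to a Gorenstein ring, and this condition means that $\cT_\xi$ is a maximal Cohen--Macaulay module. Where $\mu$ is smooth it is then locally free.

Let $\theta$ be generic. By \cite[Proposition 2.1, Theorem 3.2 and \S5.1]{HLS}, the stabilizers on $X^{ss,\theta}$ are finite, and restriction identifies $\bigoplus_\kappa\cW_\xi$ with the category of factorizations of $f_\xi$ on $X^{ss,\theta}/G$. A critical point $(w,x)$ of $f_\xi$ is fixed by $\exp(tx)$, so it has $x=0$ if it is semistable. We may therefore replace $X^{ss,\theta}$ by its open subset $W^{ss,\theta}\times\g$. Koszul duality turns the resulting category into $D^b(\operatorname{coh}\cY_\xi^{ss,\theta})$. As $\mu$ is smooth on $W^{ss,\theta}$, the claim follows from \eqref{m1}.
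\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}\eqref{m4}]
We first check that $\cW_\xi\ne0$. The $\beta_j$ generate $X(T/Z)$, so the translates of $\nabla$ by this lattice cover $X(T)_{\mathbb R}$. Hence $U\ne0$. Let $X^\circ\subset X$ be the saturated open set of points with closed orbit and stabilizer $Z$. On $X^\circ$ the bundle $U\otimes\cO$ generates all sheaves with $Z$-character $\kappa$. So for the factorization $K_\xi\otimes U$, the resolution in the proof of Lemma \ref{lem:adj} is exact on $X^\circ$. Thus $\pr(K_\xi\otimes U)\cong K_\xi\otimes U$ there. This is non-zero, because by hypothesis $X^\circ$ contains a point $(w,0)$ with $\mu(w)=\xi$.

Let $Y^\circ\subset Y_\xi$ be the open set of closed orbits with stabilizer $Z$. It is smooth and symplectic of dimension $d$. All orbit type strata of $Y_\xi$ are symplectic (cf.\ \cite{SL}), hence of even dimension. So the complement of $Y^\circ$ has codimension at least $2$.

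Over $Y^\circ$ the stack $\cY_\xi$ is a $Z$-gerbe, and $\cT_\xi$ is a vector bundle with $Z$-character $\kappa$. The non-zero algebra $\Lambda_\xi$ is Cohen--Macaulay of dimension $d$. So this bundle is non-zero, and $\Lambda_\xi$ is the algebra of sections of the Azumaya algebra $\mathcal{E}nd(\cT_\xi)$ on $Y^\circ$. Its centre is $k[Y^\circ]$, which is the normalization of $k[Y_\xi]$.

The centre is a summand of $\Lambda_\xi$ by the reduced trace, so it is Cohen--Macaulay. Its canonical module is trivialized by the symplectic form, so it is Gorenstein. Hence $\Lambda_\xi$ is a twisted NCCR. If $\kappa$ extends to a character of $G$, then twisting by its inverse makes $\cT_\xi$ descend to $Y^\circ$, and the Azumaya algebra is trivial.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:quiver}]
By \cite{CB1,CB2,CB3}, $\mathfrak M_\xi(v)$ is normal, and it is a product of symmetric powers of varieties $\mathfrak M_\xi(v')$ for which $\mu^{-1}(\xi)$ is irreducible and contains a simple representation. Factors which are points may be ignored, and the others have dimension at least $2$. If $A$ is a twisted NCCR of such a factor, then $A^{\otimes m}\rtimes S_m$ is one for its $m$-th symmetric power, since $S_m$ acts freely in codimension one. Tensor products give twisted NCCRs of products. Both operations preserve Koszulity. So we may assume that $v$ itself has the stated properties.

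Let $G$ be the identity component of the kernel of $\prod_i\det_i$ on $\prod_i\mathrm{GL}(v_i)$, and let $N$ be the space of representations of the quiver. Then $Y_\xi=\mathfrak M_\xi(v)$. The kernel $Z$ is the finite group of scalars in $G$, and a simple representation has a closed orbit with stabilizer $Z$. It remains to find a generic pair.

Let $\kappa$ be the tautological character of the scalars. The $\chi\in X(T)$ with $\chi|_Z=\kappa$ correspond to the characters $\tilde\chi$ of total degree $1$ of the diagonal torus of $\prod_i\mathrm{GL}(v_i)$. Take $\delta=\sum_i\delta_i\det_i$ general subject to $\delta\cdot v=1$.

The $T$-weights of $N$ are differences of coordinate characters. Hence a facet of $\nabla$ has as normal vector $\lambda$ the indicator function of a proper non-empty set of basis vectors. Let $v'$ be the dimension vector of this set and put $v''=v-v'$. If $\chi$ lies on the corresponding facet of $\delta+\nabla$, then
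\[
\langle\lambda,\tilde\chi\rangle=\delta\cdot v'+\frac12\sum_{i\to j}(v'_iv''_j+v''_iv'_j).
\]
The left-hand side is an integer. If $v'$ is not proportional to $v$, then the right-hand side is not an integer, as $\delta$ is general. If $v'=tv$ with $0<t<1$, then $v_i'v_j''=v_i''v_j'$, and the right-hand side lies in $t+\mathbb Z$. So $(\delta,\kappa)$ is generic, and Theorem \ref{th:main}\eqref{m4} and \eqref{m5} apply.
\end{proof}

\end{document}
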